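\documentclass[reqno,a4paper]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newtheorem{cond}{Condition}
\DeclareMathOperator\ch{ch}
\DeclareMathOperator\ex{ex}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}

\begin{document}

\title[Gap labels of Schr\"odinger operators]{$C^*$-algebras of cut lattices and gap labels of Schr\"odinger operators with real potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Schr\"odinger operators on $\Z^d$ whose real potential is sampled along the orbits of a minimal Cantor system. Bellissard's gap-labelling conjecture predicts that, in a spectral gap, the integrated density of states lies in the frequency module. We show that for these operators the prediction is true if $d\le5$ and false for every $d\ge6$. We also find the least integer that multiplies all gap labels into the frequency module. It equals $\lfloor d/2\rfloor!$ if $d\equiv1,2,3\pmod 8$ and $\lfloor d/2\rfloor!/2$ otherwise. The extremal potentials are obtained by cutting the lattice along the orbit of the boundary of a cube, at infinitely many scales, and passing to the crossed product of the limit space.
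\end{abstract}

\maketitle

\section{Introduction}

Our purpose is to settle, in all dimensions, the gap-labelling problem for the operators
\begin{equation}\label{eq-H}
(H_\omega\psi)(x)=\sum_{|y-x|=1}\psi(y)+V(T_x\omega)\psi(x),\qquad \psi\in l^2(\Z^d).
\end{equation}
Here $T$ is a minimal action of $\Z^d$ on a Cantor set and $V$ is a real function on this set. Such operators model electrons in aperiodic solids. Their integrated density of states is constant in each spectral gap, and its value there is called the label of the gap. Bellissard~\cite{Bel} conjectured that every label is an integer combination of frequencies of finite patterns.

The conjecture is known for $d\le3$, see~\cite{Bel,vE,BKL}. The papers~\cite{BBG,BO,KP} state it for all $d$. They express a label as the top component of a Chern character and then use the integrality of this component. It was pointed out in~\cite{BM,ADRS} that integrality had not been proved in high dimensions. Akkermans, Don, Rosenberg and Schochet~\cite{ADRS} obtain the statement for $d\le3$, and up to an integer factor in general. Liu, Rosenberg and Trevi\~no~\cite{LRT} then found a four-dimensional substitution whose Chern character is not an integral isomorphism. See also~\cite{Mat} for recent work on gap labelling and the HK conjecture.

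This line of work is based on complex $K$-theory. The operator~\eqref{eq-H}, however, commutes with complex conjugation, and we show that this symmetry affects the answer. The conjecture holds for~\eqref{eq-H} in dimensions four and five, and fails in every dimension $d\ge6$. In particular, the statement of~\cite{BBG,BO,KP} cannot hold in these dimensions. Theorem~\ref{th-main} gives the exact factor by which it fails. This factor depends on $d$ modulo $8$.

The method for the lower bounds loosely resembles that of Baldare, Nazaikinskii, Savin and Schrohe~\cite{BNSS}. To treat boundary value problems with shifts, they cut a manifold along the orbit of a boundary, couple the pieces by transmission conditions, and pass to the limit of the cut spaces. Operators are then studied in the crossed product of this limit by means of trajectory representations. Our construction can be described in similar terms, with the lattice and the boundary of a large cube, although no theorem of~\cite{BNSS} is needed. In our setting, the contents of the cubes determine the frequencies, while the transmission conditions on the cuts carry a class in real $K$-theory. The two can be controlled separately.

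Several other ingredients have well-known relatives. The limit spaces are of Toeplitz type, see~\cite{Dow}. Lemma~\ref{lem-full} is a form of Liv\v{s}ic's theorem, and Lemma~\ref{lem-texture} is a lattice analogue of the description of null Lagrangians in~\cite{Tak}. The simulation in Section~\ref{sec4} resembles the subdivision gadgets of~\cite{OT}.

The paper is organized as follows. Section~\ref{sec2} fixes the notation and states the theorem. In Section~\ref{sec3} we construct the cut spaces and show that their frequency modules can be made to avoid prescribed numbers. In Section~\ref{sec4} we prove that every real projection in the crossed product gives rise to a gap of an operator~\eqref{eq-H}. Section~\ref{sec5} contains the topological computations and the proof of the theorem. The results quoted from the literature are listed in the appendix.

\section{Schr\"odinger Operators on Cantor Systems}\label{sec2}

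\subsection*{Basic definitions.}
A \emph{system} $(X,\mu)$ is a free minimal action $x\mapsto T_x$ of $\Z^d$ on a Cantor set $X$, together with an ergodic invariant probability measure $\mu$. It is \emph{strictly ergodic} if there is no other invariant probability measure. Its \emph{frequency module} is the group
$$
F(X)=\mu(C(X,\Z))\subset\R .
$$

The crossed product $A(X)=C(X)\rtimes\Z^d$ is the completion of the algebra of finite sums $a=\sum f_xu_x$, where $f_x\in C(X)$. Each $\omega\in X$ defines a faithful \emph{trajectory representation}
$$
[\pi_\omega(a)\psi](y)=\sum_xf_x(T_y\omega)\psi(y+x),\qquad\psi\in l^2(\Z^d).
$$
The formula $\tau(a)=\mu(f_0)$ defines a trace, which we extend to matrices without normalization. The sums with real coefficients generate a real $C^*$-algebra $A_\R(X)$. A \emph{real projection} is a self-adjoint projection in a matrix algebra over $A_\R(X)$.

Given $V\in C(X,\R)$, we have $H_\omega=\pi_\omega(H)$, where $H=\sum_{|x|=1}u_x+V\in A_\R(X)$. If $E$ is outside the spectrum of $H$, then $P_E=\chi_{(-\infty,E)}(H)$ is a real projection. By Shubin's formula~\cite{Bel}, the integrated density of states at $E$ is the \emph{gap label}
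$$
\mathcal N(E)=\tau(P_E).
$$

\subsection*{Statement of the result.}
Throughout the paper $n=\lfloor d/2\rfloor$. We set
$$
m_d=\begin{cases}n!&\text{if }d\equiv1,2,3\pmod8,\\ n!/2&\text{if }d\equiv0,4,5,6,7\pmod8.\end{cases}
$$
The first values are
$$
\begin{array}{c|cccccc}
d&1,\dots,5&6,7&8&9&10,11&12,13\\ \hline
m_d&1&3&12&24&120&360
\end{array}
$$

\begin{theorem}\label{th-main}
Let $d\ge1$.
\begin{enumerate}
\item[1)] For every system $(X,\mu)$ and every real projection $p$ one has $m_d\tau(p)\in F(X)$. In particular, $m_d\,\mathcal N(E)\in F(X)$ for every $V\in C(X,\R)$ and every $E$ outside the spectrum.
\item[2)] Let $m$ be an integer such that $m\,\mathcal N(E)\in F(X)$ for all strictly ergodic systems, all locally constant $V\colon X\to\R$, and all $E$ outside the spectrum. Then $m_d$ divides $m$.
\end{enumerate}
\end{theorem}

\begin{cor}
The gap-labelling conjecture holds for all operators~\eqref{eq-H} in dimension $d$ if and only if $d\le5$.
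\end{cor}

\begin{remark}
If $V$ is locally constant, then the frequency of every finite pattern of the sequence $V(T_x\omega)$ lies in $F(X)$. Thus for $d\ge6$ there is a potential with finitely many values and a gap whose label is not an integer combination of the pattern frequencies of this potential.
\end{remark}

\subsection*{Induced actions.}
Given a $\Z^d$-space $W$ and an integer $Q\ge1$, let $W^{(Q)}$ be the quotient of $\Z^d\times W$ by the relation $(x+Qz,\varphi)\sim(x,T_z\varphi)$. The group $\Z^d$ acts on it by translations of the first coordinate. If $X$ is a strictly ergodic system, then so is $X^{(Q)}$. In this case
\begin{equation}\label{eq-ind}
F(X^{(Q)})=Q^{-d}F(X),\qquad A(X^{(Q)})\simeq{\rm Mat}_{Q^d}(A(X)),
\end{equation}
and the trace of $X^{(Q)}$ corresponds to $Q^{-d}\tau$. We write $I_Q=\{0,\dots,Q-1\}^d$.

\section{Cutting the Lattice along the Orbit of a Boundary}\label{sec3}

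\subsection*{Configuration spaces.}
A \emph{configuration} is a map $\varphi\colon\Z^d\to S$, where $S$ is a finite set with a distinguished element $o$. The constant configuration with this value is also denoted by $o$. The \emph{support} of $\varphi$ is the set where $\varphi\ne o$, and $\varphi$ is \emph{finite} if its support is finite. We use two families of compact $\Z^d$-spaces $W$.

\begin{example}[gauge fields]\label{ex-gauge}
Let $n\ge3$, $N=n!$, $S=C=\Z/N$ and $o=0$. Put
$$
\beta(x,y)=\sum_{i=1}^nx_{2i-1}y_{2i}\bmod N,\qquad (T_x\varphi)(y)=\varphi(x+y)+\beta(x,y).
$$
Then $T_xT_y\varphi=T_{x+y}\varphi+\beta(y,x)$. Hence $\Z^d$ acts on the space $W=C^{\Z^d}/C$ of configurations modulo additive constants. For $x\in N\Z^d$ the map $T_x$ is the ordinary shift.
\end{example}

\begin{example}[textures]\label{ex-texture}
Let $S$ be the vertex set of a finite connected simplicial complex $B$. Let $W$ consist of the configurations whose values on each unit cube $x+\{0,1\}^d$ span a simplex. The group acts by ordinary shifts, and only configurations from $W$ are considered. Each of them extends to a map $|\varphi|\colon\R^d\to B$ that is affine on the simplices
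$$
[x,\ x+e_{i_1},\ x+e_{i_1}+e_{i_2},\ \dots,\ x+e_{i_1}+\dots+e_{i_d}]
$$
of the standard triangulation. A finite configuration therefore defines a class $[\varphi]\in\pi_d(B,o)$. In this example we set $N=1$ and $\beta=0$.
\end{example}

In both examples finite configurations are dense in $W$. This is clear for gauge fields. For a texture $\varphi$ and $r\ge1$, let $P(x)$ be obtained by truncating each coordinate of $x$ to the interval $[-\rho,\rho]$, where $\rho=\max(0,2r-|x|_\infty)$. The map $P$ sends unit cubes into unit cubes, so that $\varphi\circ P\in W$. This configuration equals $\varphi$ on $[-r,r]^d$ and equals $\varphi(0)$ outside a bounded set. It remains to pass from $\varphi(0)$ to $o$ along an edge path, using one concentric cubic shell for each vertex of the path.

\subsection*{Null functions.}
A function $u\colon W\to\Q$ is \emph{local of radius} $r\ge1$ if $u(\varphi)$ depends only on the restriction of $\varphi$ to $[-r,r]^d$. All elements of $C(W,\Z)$ are local. For a local function $u$ and a finite configuration $\varphi$ we set
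$$
\overline u=N^{-d}\sum_{x\in I_N}u(T_xo),\qquad \ex(u,\varphi)=\sum_{x\in\Z^d}\bigl(u(T_x\varphi)-u(T_xo)\bigr).
$$
The second sum has finitely many nonzero terms.

\begin{definition}
A local function $u$ is \emph{null} if $\overline u=0$ and $\ex(u,\varphi)=0$ for all finite configurations $\varphi$.
\end{definition}

\subsection*{Cuts and transmission conditions.}
Let $q\equiv1\pmod{N^n}$ be large. The orbit of the boundary of $I_q$ under $q\Z^d$ cuts the lattice into the cubes $qx+I_q$. We fill all cubes in essentially the same way and let a configuration $\varphi\in W$ prescribe how they are joined.

For gauge fields put $b=0$. For textures choose, for each vertex $a$, a sequence $a=a_0,a_1,\dots,a_b=o$ in which consecutive vertices are equal or adjacent, with $b$ independent of $a$. Denote the distance from $y\in I_q$ to the boundary by $t(y)=\min_i\min(y_i,q-1-y_i)$. Let $g$ be a configuration supported in $\{y\in I_q\mid t(y)>b\}$. For $a\in S$ and $y\in I_q$ define
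$$
g_a(y)=g(y)+a\quad\text{for gauge fields},\qquad
g_a(y)=\begin{cases}a_{t(y)},&t(y)\le b,\\ g(y),&t(y)>b,\end{cases}\quad\text{for textures}.
$$
The \emph{substitution} with data $(q,g)$ is the map $\sigma\colon W\to W$ given by
$$
(\sigma\varphi)(qx+y)=g_{\varphi(x)}(y)-\beta(x,y),\qquad x\in\Z^d,\ y\in I_q .
$$
It preserves textures, because on a unit cube that crosses a cut the configuration $\sigma\varphi$ takes only values that $\varphi$ takes on a unit cube. Since $q\equiv1\pmod N$ and $\beta$ is bilinear, we have
\begin{equation}\label{eq-inter}
\sigma T_x=T_{qx}\sigma .
\end{equation}
For a local function $u$ set
$$
(\sigma^*u)(\varphi)=\sum_{y\in I_q}u(T_y\sigma\varphi).
$$
This operation preserves integrality and does not increase the radius $r$. If $t(y)>b+r$, then $u(T_y\sigma\varphi)=u(T_yg)$. Therefore,
\begin{equation}\label{eq-est}
\Bigl|(\sigma^*u)(\varphi)-\sum_{y\in I_q}u(T_yg)\Bigr|\le4d(b+r+1)\|u\|_\infty\,q^{d-1}\qquad\text{for all }\varphi\in W .
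\end{equation}
We say that $\sigma$ is \emph{$R$-complete} if for each $\varphi\in W$ there is $y\in N\Z^d\cap I_q$ such that $t(y)>b+R$ and $T_yg=\varphi$ on $[-R,R]^d$.

\begin{lemma}\label{lem-step}
Suppose that a local function $u$ is not null. For each $R$ there are $R$-complete substitutions with arbitrarily large $q$ such that $\sigma^*u$ is everywhere positive or everywhere negative.
\end{lemma}

\begin{proof}
By density, finitely many finite configurations realize all restrictions to $[-R,R]^d$. We place well separated translates of them by vectors of $N\Z^d$ in a part of $I_q$ whose size does not depend on $q$. This ensures $R$-completeness.

If $\overline u\ne0$, we put $g=o$ elsewhere. The sum in~\eqref{eq-est} is then $\overline u\,q^d+O(q^{d-1})$. If $\overline u=0$, we choose a finite $\varphi$ with $\ex(u,\varphi)\ne0$ and a multiple $L$ of $N$ that is large compared with the radius of $u$ and the support of $\varphi$. We fill the rest of the cube with those translates of $\varphi$ by $L\Z^d$ that fit into it. The sum is then $\ex(u,\varphi)(q/L)^d+O(q^{d-1})$. In both cases the claim follows from~\eqref{eq-est}.
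\end{proof}

\subsection*{The limit of the cut spaces.}
Let $h$ be a local function and $k>1$ an integer. We impose two conditions.

\begin{cond}\label{cond1}
The function $\sigma^*h-h$ is integer-valued for every substitution $\sigma$.
\end{cond}

\begin{cond}\label{cond2}
If $ih-f$ is null for some $i\in\Z$ and $f\in C(W,\Z)$, then $k$ divides $i$.
\end{cond}

\begin{prop}\label{prop-cut}
Under Conditions~\ref{cond1} and~\ref{cond2} there is a strictly ergodic system $(X,\mu)$ with a continuous equivariant map $X\to W$ such that, for $i\in\Z$,
$$
i\mu(h)\in F(X)\quad\Longrightarrow\quad k\text{ divides }i .
$$
Here $h$ is regarded as a function on $X$.
\end{prop}

\begin{proof}
1. Let $\mathcal U$ be the countable set of functions $ih-f$, where $k\nmid i$ and $f\in C(W,\Z)$. It contains no null functions, and $\sigma^*\mathcal U\subset\mathcal U$ for all $\sigma$. List all pairs $(j,u)\in\Z_{\ge0}\times\mathcal U$ as a sequence $(j_l,u_l)$, $l\ge0$, with $j_l\le l$. Using Lemma~\ref{lem-step}, choose inductively $l$-complete substitutions $\sigma_l$ of sizes $q_l\ge l+2$ such that
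\begin{equation}\label{eq-sign}
\sigma_l^*\sigma_{l-1}^*\cdots\sigma_{j_l}^*u_l\quad\text{is everywhere positive or everywhere negative.}
\end{equation}
Put $Q_j=q_0\cdots q_{j-1}$ and $X_j=W^{(Q_j)}$, so that $X_0=W$. By~\eqref{eq-inter}, the formula $[x,\varphi]\mapsto[x,\sigma_j\varphi]$ defines an equivariant map $X_{j+1}\to X_j$. We set
$$
X=\varprojlim X_j .
$$
This is a nonempty, compact, metrizable, totally disconnected space. The action is free, since $X$ maps equivariantly to each $\Z^d/Q_j\Z^d$.

2. Let $\mu$ be an invariant probability measure on $X$. Restrict its image in $X_j$ to the subset $\{[0,\varphi]\}\simeq W$ and multiply by $Q_j^d$. We obtain probability measures $\nu_j$ on $W$ satisfying
\begin{equation}\label{eq-nu}
\nu_j(u)=q_j^{-d}\nu_{j+1}(\sigma_j^*u),\qquad F(X)=\bigcup_jQ_j^{-d}\nu_j(C(W,\Z)).
\end{equation}
For a local function $u$ and $l\ge j$, let $u_{j,l}=(Q_j/Q_l)^d\sigma_{l-1}^*\cdots\sigma_j^*u$. Then $\nu_j(u)=\nu_l(u_{j,l})$. Neither the norm nor the radius of $u_{j,l}$ increases with $l$. By~\eqref{eq-est}, the oscillation of $u_{j,l+1}$ is $O(1/q_l)$. Hence $\nu_j(u)$ does not depend on $\mu$, and the invariant measure is unique.

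3. Every nonempty open subset of $X$ contains a translate of a nonempty set of the form $\{\text{the }j\text{th coordinate is }[0,\varphi],\ u(\varphi)=1\}$, where $u$ is a local indicator function. In this case each $u_{j,l}$ is nonnegative and not identically zero. If $l$ exceeds the radius of $u$, then $u_{j,l+1}>0$ everywhere, because $\sigma_l$ is $l$-complete. Thus $\nu_j(u)>0$, and $\mu$ has full support. A uniquely ergodic action with this property is minimal. Since the action is also free, $X$ is a Cantor set.

4. Suppose that $i\mu(h)=Q_j^{-d}\nu_j(f)$ with $f\in C(W,\Z)$. By Condition~\ref{cond1} and~\eqref{eq-nu}, we have $\mu(h)=Q_j^{-d}\nu_j(h+f')$ with $f'\in C(W,\Z)$. Hence $\nu_j(u)=0$ for $u=ih-(f-if')$. If $k\nmid i$, then $(j,u)$ occurs in our list, and this contradicts~\eqref{eq-sign} and~\eqref{eq-nu}.
\end{proof}

\section{Application to Scalar Potentials}\label{sec4}

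We now show that, as far as labels modulo frequencies are concerned, the operators~\eqref{eq-H} are as general as arbitrary real projections.

For an invertible self-adjoint matrix $a$ over $A(X)$ put $\iota(a)=\tau(\chi_{(-\infty,0)}(a))$. This number is locally constant in $a$. Also $\iota(c^*ac)=\iota(a)$ for invertible $c$, as one sees from the polar decomposition of $c$. If $a=(a_{ij})$ is a self-adjoint $2\times2$ block matrix and $a_{22}$ is invertible, then $a$ is congruent to
\begin{equation}\label{eq-schur}
(a_{11}-a_{12}a_{22}^{-1}a_{21})\oplus a_{22}.
\end{equation}
Suppose instead that $a_{11}$ is invertible, and let $P$ be a constant positive definite matrix. Applying~\eqref{eq-schur} to $a+t(0\oplus P)$, we see that for large $t>0$ this element is invertible and
\begin{equation}\label{eq-pen}
\iota(a+t(0\oplus P))=\iota(a_{11}).
\end{equation}

\begin{prop}\label{prop-pot}
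Let $d\ge3$, let $(X,\mu)$ be strictly ergodic, and let $p$ be a real projection. There are an integer $L$ and a locally constant $V\colon X^{(L)}\to\R$ such that $0$ is outside the spectrum of the operator~\eqref{eq-H} and
$$
\mathcal N(0)\in L^{-d}\tau(p)+F(X^{(L)}).
$$
\end{prop}

\begin{proof}
1. Approximate $1-2p$ by a self-adjoint matrix $a$ whose entries are finite sums with real, locally constant coefficients. Then $a$ is invertible and $\iota(a)=\tau(p)$. In the trajectory representations, $a$ is a weighted adjacency operator with a diagonal term on a locally finite graph. The group $\Z^d$ acts freely on this graph with finitely many orbits of vertices.

2. We reduce the degrees to at most $3$. Replace each vertex $v$ by a path $v_1,\dots,v_D$, with $D$ larger than all degrees. Attach the edges at $v$ to distinct vertices of this path, in a periodic way, and put the diagonal term at $v_1$. To the resulting quadratic form add
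$$
t\sum_v\sum_{i<D}|\psi(v_i)-\psi(v_{i+1})|^2 .
$$
Take $\psi(v_1)$ and the differences as new variables. This is a constant invertible change of variables, and where the differences vanish we recover the form of $a$. By~\eqref{eq-pen}, for large $t$ we obtain an invertible element $a'$ with $\iota(a')=\tau(p)$ on a periodic graph $\Gamma$ of degree at most $3$. After a small perturbation, all edge weights are locally constant functions without zeros.

3. For some $L$, a subdivision of $\Gamma$ is an induced subgraph of the lattice $\Z^d$, in such a way that the action of $x$ becomes translation by $Lx$ and every edge is subdivided. To see this, place the vertices of $\Gamma/\Z^d$ at distinct rational points of $\T^d$. Start the edges at each vertex in distinct coordinate directions. Complete them, one at a time and in the prescribed homotopy classes, to disjoint simple arcs made of segments parallel to the axes with rational endpoints. This is possible by general position, since $d\ge3$. The lifted graph lies in a grid of some mesh $1/L'$. In the grid of mesh $1/(3L')$ it is an induced subgraph, and we take $L=3L'$.

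4. We define a potential on this subgraph. Suppose that an edge of weight $w$ has become a path with $\ell\ge1$ interior vertices. The restriction of~\eqref{eq-H} to these vertices is a Jacobi matrix $J$ of size $\ell$. Eliminating them by~\eqref{eq-schur} produces the weight $(-1)^\ell/\det J$ between the endpoints and changes the two diagonal entries. Let the potential be $3$ at the first $\ell-1$ interior vertices. Then $\det J$ is a nonconstant affine function of the last value, and we choose this value so that $(-1)^\ell/\det J=w$.

Next we choose the potential at the vertices of $\Gamma$ so that, after all eliminations, the diagonal is that of $a'$. All these values are locally constant functions on $X$. The operator $a''$ so obtained on the subgraph is congruent to the direct sum of $a'$ and finitely many invertible, locally constant matrix functions $J$. Each $\iota(J)$ is the integral of the number of negative eigenvalues of $J$. Hence $\iota(a'')\in\tau(p)+F(X)$.

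5. Let the potential be a large constant at all remaining lattice points. Its value at $Lx+y$, $y\in I_L$, now has the form $V_y(T_x\omega)$, so it is given by a locally constant function on $X^{(L)}$. By~\eqref{eq-pen} and~\eqref{eq-ind}, the operator~\eqref{eq-H} is invertible and $\mathcal N(0)=L^{-d}\iota(a'')$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec5}

We use the facts (A1)--(A6) from the appendix. In particular, $Y$ denotes the suspension of a system and $c\colon KO^*\to K^*$ is complexification.

\subsection*{Denominators in real $K$-theory.}
The following observation accounts for the factor $2$ in $m_d$.

\begin{lemma}\label{lem-even}
Let $E$ be a real vector bundle over the reduced suspension of a compact space. Then $c_j(E\otimes\mathbb C)$ is divisible by $2$ in integral cohomology for all $j\ge1$.
\end{lemma}

\begin{proof}
Its reduction modulo $2$ is $w_{2j}(E\oplus E)=w_j(E)^2$, and products of classes of positive degree vanish on a suspension.
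\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-main}, part 1)]
By (A2) and (A3), $\tau(p)=\pm\rho(\ch_d(c\xi))$ for some $\xi\in KO^d(Y)$. By (A1), $\rho$ maps integral classes to $F=F(X)$.

1. If $d=2n$, then $n!\ch_d$ is an integral polynomial in Chern classes by (A4). If $d=2n+1$, we regard $c\xi$ as a class on $\Sigma Y_+$, where $\ch_{d+1}=\pm c_{n+1}/n!$. In both cases
\begin{equation}\label{eq-nfact}
n!\,\tau(p)\in F .
\end{equation}
This proves the claim for $d\equiv1,2,3\pmod8$.

2. Let $d=8l$. Then $\xi$ is a difference of real bundles. The odd Chern classes of a complexified real bundle vanish rationally, and its Chern roots come in pairs $\pm z_i$. Since $n$ is even, $n!\ch_d=2\sum z_i^n$ is twice an integral polynomial in the Pontryagin classes. Hence $(n!/2)\tau(p)\in F$.

3. Let $d=8l-s$ with $1\le s\le4$. Then $KO^d(Y)\simeq\widetilde{KO}{}^0(\Sigma^sY_+)$, and this isomorphism is compatible with complexification and the Chern character. Thus $\ch_d(c\xi)$ is the desuspension of $\pm c_{4l}(E\otimes\mathbb C)/(4l-1)!$ for a real bundle $E$ over $\Sigma^sY_+$. Lemma~\ref{lem-even} gives
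$$
\tfrac12(4l-1)!\,\tau(p)\in F .
$$
Here $n=4l-1$ or $n=4l-2$. In either case the greatest common divisor of $(4l-1)!/2$ and $n!$ is $n!/2$. Together with~\eqref{eq-nfact}, this proves the claim.
\end{proof}

\subsection*{Local functions on full shifts.}
For a finite set $S$ with a distinguished element $o$, let $M_S=C(S^{\Z^d},\Z)/\Z$ be the group of integer-valued local functions modulo constants.

\begin{lemma}\label{lem-full}
Let a subgroup $\Lambda\subset\Z^d$ of finite index act by ordinary shifts. Then $H^j(\Lambda;M_S)=0$ for $j\ne d$, and the group of coinvariants $H^d(\Lambda;M_S)=(M_S)_\Lambda$ is torsion-free. The class of $u$ in this group is zero if
$$
\sum_{x\in\Lambda}\bigl(u(T_x\varphi)-u(o)\bigr)=0\quad\text{for all finite }\varphi\in S^{\Z^d}.
$$
\end{lemma}

\begin{proof}
For a finite $\varphi\ne o$, let $\chi_\varphi$ be the indicator of the set of configurations that agree with $\varphi$ on its support. These functions form a basis of $M_S$, and $\Lambda$ permutes them freely. So $M_S$ is a free $\Z[\Lambda]$-module, which gives the first two assertions. Write the class of $u$ as $\sum\lambda_\varphi[\chi_\varphi]$, with one $\varphi$ from each orbit. If it is nonzero, choose $\varphi$ with $\lambda_\varphi\ne0$ and with the smallest number of points in its support. For this $\varphi$ the sum in the statement equals $\lambda_\varphi$.
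\end{proof}

\subsection*{Gauge fields.}
In this subsection $W$ is the space of Example~\ref{ex-gauge}.

\begin{lemma}\label{lem-gauge}
If $f\in C(W,\Z)$, $\lambda\in N^{-n}\Z$ and $f-\lambda$ is null, then $\lambda\in n!\,N^{-n}\Z$.
\end{lemma}

\begin{proof}
1. We show that $v=N^n(f-\lambda)$ is a torsion element of $C(W,\Z)_{\Z^d}$. Put $\Lambda=N\Z^d$ and $v'=\sum_{y\in I_N}v\circ T_y$, and regard $v'$ as a function on $C^{\Z^d}$. Since $v$ is null, Lemma~\ref{lem-full} shows that $v'$ is the sum of a $\Lambda$-coboundary and a constant. The constant is $v'(o)=N^d\overline v=0$. Summing over the action of $C$, we find that $Nv'$ is a coboundary in $C(W,\Z)$. Therefore $N^{d+1}[v]=0$.

2. The maps $T_x$ and the additions of constants generate a central extension $G$ of $\Z^d$ by $C$, acting on $C^{\Z^d}$. The group $\Lambda$ is a central subgroup of $G$ of finite index. By Lemma~\ref{lem-full} and the Hochschild--Serre spectral sequence, $H^j(G;M_C)=0$ for $j<d$, and $H^d(G;M_C)=H^d(\Lambda;M_C)^{G/\Lambda}$ is torsion-free.

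Next, $C(C^{\Z^d},\Z)\simeq C(W,\Z)\otimes\Z[C]$ as a $C$-module. Hence the cohomology of $G$ with these coefficients is $H^*(\Z^d;C(W,\Z))$. We obtain an exact sequence
$$
0\longrightarrow H^d(G;\Z)\longrightarrow C(W,\Z)_{\Z^d}\longrightarrow H^d(G;M_C).
$$
Let $\varepsilon_1,\dots,\varepsilon_d$ be the standard generators of $H^1(\Z^d;\Z)$. The class of the constant function $1$ is the image of $\varepsilon=\varepsilon_1\cdots\varepsilon_d$. By step 1, the image of $[f]$ in the last group is torsion and hence zero. Thus $[f]$ comes from a class $y\in H^d(G;\Z)$, and $y=\lambda\varepsilon$ in rational cohomology.

3. Up to sign, the class of the extension $G$ is the reduction modulo $N$ of $\theta=\sum_{i=1}^n\varepsilon_{2i-1}\varepsilon_{2i}$. So the classifying space of $G$ is the homotopy fibre of the corresponding map $\T^d\to K(\Z/N,2)$. Equivalently, it is the circle bundle over $\T^d\times\mathbb CP^\infty$ with Euler class $Nz-\theta$, where $z$ generates $H^2(\mathbb CP^\infty;\Z)$. Multiplication by this class is injective, and the Gysin sequence gives$$
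H^*(G;\Z)=H^*(\T^d;\Z)[z]/(Nz-\theta).
$$
Rationally $z=\theta/N$. A monomial $z^j\varepsilon_{i_1}\cdots\varepsilon_{i_{d-2j}}$ is therefore equal to $0$ or to $\pm j!\,N^{-j}\varepsilon$. As $N=n!$, each number $j!\,N^{-j}$ with $0\le j\le n$ is an integer multiple of $n!\,N^{-n}$. The same is then true of $\lambda$.
\end{proof}

\begin{prop}\label{prop-gauge}
For $d\ge6$ there are a strictly ergodic system $(X,\mu)$ and a real projection $p$ such that $i\tau(p)\in F(X)$ only if $n!/2$ divides $i$.
\end{prop}

\begin{proof}
Take the constant function $h=2N^{-n}$ and $k=n!/2$. Condition~\ref{cond1} holds since $q\equiv1\pmod{N^n}$, and Condition~\ref{cond2} holds by Lemma~\ref{lem-gauge}. Let $X$ be given by Proposition~\ref{prop-cut}. It remains to find a real projection of trace $2N^{-n}$.

Put $\zeta=e^{2\pi\sqrt{-1}/N}$ and $f_j(\varphi)=\zeta^{\varphi(e_j)-\varphi(0)}$. These functions on $W$ define unitaries $U_j=f_ju_{e_j}\in A(X)$. In the trajectory representation at a point over $\varphi$, we have
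$$
(U_j\psi)(x)=\zeta^{\varphi(x+e_j)-\varphi(x)+\beta(x,e_j)}\psi(x+e_j).
$$
Conjugation by the multiplication operator $\zeta^{\varphi(x)}$ removes $\varphi$ from this formula. It follows that $U_{2j-1}U_{2j}=\zeta U_{2j}U_{2j-1}$ for $j\le n$ and that all other pairs commute. Moreover, $\tau$ vanishes on all nontrivial monomials in the $U_j$. By (A6), the algebra generated by $U_{2j-1}$ and $U_{2j}$ contains a projection $p_j$ of trace $1/N$. The product $p_1\cdots p_n$ is a projection of trace $N^{-n}$. Write it as $a+\sqrt{-1}\,a'$ with $a,a'\in A_\R(X)$. Then
$$
p=\begin{pmatrix}a&-a'\\a'&a\end{pmatrix}
$$
is a real projection of trace $2N^{-n}$.
\end{proof}

\subsection*{Textures.}
When $d\equiv1,2,3\pmod8$, Proposition~\ref{prop-gauge} misses a factor of $2$. To recover it we use the space $W$ of Example~\ref{ex-texture}.

Let $\eta$ be an alternating rational simplicial $d$-cocycle on $B$ that takes integer values on $\pi_d(B)$. Let $h(\varphi)$ be the value of $\eta$ on the image under $|\varphi|$ of the triangulated cube $[0,1]^d$. Then $\overline h=0$ and $\ex(h,\varphi)=\langle\eta,[\varphi]\rangle$ for finite $\varphi$.

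The function $h$ satisfies Condition~\ref{cond1}. Indeed, consider the terms of the sum defining $(\sigma^*h)(\varphi)$. Those with all $y_i<q-1$ add up to the value of $\eta$ on the block $g_{\varphi(0)}$. This block is constant on its boundary, so the value is an integer. The term with all $y_i=q-1$ equals $h(\varphi)$. In each remaining term the configuration on the unit cube does not depend on one of the coordinates, so all simplices degenerate and the term is zero.

The next lemma says that a local integer-valued formula for a homotopy invariant comes from integral cohomology.

\begin{lemma}\label{lem-texture}
Let $d\ge2$, and suppose that $ih-f$ is null, where $i\in\Z$ and $f\in C(W,\Z)$. Then there is $y\in H^d(B;\Z)$ such that $\langle y,\alpha\rangle=i\langle\eta,\alpha\rangle$ for all $\alpha\in\pi_d(B)$.
\end{lemma}

\begin{proof}
1. We have $f(o)=0$ and $\ex(f,\varphi)=i\langle\eta,[\varphi]\rangle$. Identify a simplex $s$ of $B$ with its vertex set, so that $s^{\Z^d}\subset W$, and fix $a\in s$. Let $\psi\in s^{\Z^d}$ be equal to $a$ outside a finite set. Take a finite configuration equal to $a$ on a very large cube, and insert $\psi$ there. The homotopy class does not change, since $s$ is contractible. Hence
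$$
\sum_x\bigl(f(T_x\psi)-f(a)\bigr)=0 .
$$
By Lemma~\ref{lem-full}, the class of $f$ in $H^d(\Z^d;M_s)$ is zero for every simplex $s$.

2. For a subcomplex $B'\subset B$, let $Y_{B'}$ be the suspension of $\bigcup_{s\in B'}s^{\Z^d}$. On the suspension of $W$ consider the map
\begin{equation}\label{eq-Phi}
\Phi[\varphi,t]=\bigl(|\varphi|(t),\ t\bmod\Z^d\bigr)\in B\times\T^d .
\end{equation}
It sends $Y_{B'}$ to $B'\times\T^d$. Let $R^*(B')$ be the integral \v Cech cohomology of the cone of this restricted map, indexed so that the sequence
$$
H^j(B'\times\T^d)\longrightarrow H^j(Y_{B'})\longrightarrow R^j(B')\longrightarrow H^{j+1}(B'\times\T^d)
$$
is exact. If $B'$ consists of a simplex $s$ and its faces, then $R^j(B')=H^j(\Z^d;M_s)$ by (A1). This group vanishes for $j<d$.

The assignment $B'\mapsto Y_{B'}$ preserves unions and intersections, so $R^*$ has Mayer--Vietoris sequences. Induction on the number of simplices shows that $R^j(B')=0$ for $j<d$ and that
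$$
R^d(B')\longrightarrow\prod_{s\in B'}H^d(\Z^d;M_s)
$$
is injective. By step 1, the class $[f]\in H^d(Y_B)$ maps to zero in $R^d(B)$. Hence $[f]=\Phi^*\widetilde y$ on $Y_B$ for some $\widetilde y\in H^d(B\times\T^d;\Z)$.

3. Let $W_r\subset W$ consist of the configurations whose values on every translate of $[-r,r]^d$ span a simplex. These closed invariant sets decrease to $\bigcup_{s\in B}s^{\Z^d}$. By the continuity of \v Cech cohomology, the equality $[f]=\Phi^*\widetilde y$ holds on the suspension of $W_r$ for some $r$.

Every $\alpha\in\pi_d(B,o)$ is represented by a finite $\varphi\in W_r$. Indeed, take a representative $\R^d\to B$ equal to $o$ outside a compact set. Dilate it until each cube $x+[-r,r]^d$ is mapped into the open star of some vertex, and call this vertex $\varphi(x)$. The vertices assigned to the points of one such cube have stars with a common point, so they span a simplex. As in simplicial approximation, $|\varphi|$ is homotopic to the given map.

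4. Repeat $\varphi$ with a large period $L$. The resulting periodic orbit defines a map from $\R^d/L\Z^d$ to the suspension of $W_r$. The value of $[f]$ on this torus is $\ex(f,\varphi)$. To evaluate $\widetilde y$, decompose it by the K\"unneth formula. Let $y\in H^d(B;\Z)$ and $y_0\in H^d(\T^d;\Z)=\Z$ be its extreme components. The map from the torus to $B$ factors through $S^d$, so the other components contribute nothing. We obtain
$$
i\langle\eta,\alpha\rangle=\ex(f,\varphi)=\langle y,\alpha\rangle+L^dy_0 .
$$
Taking $\varphi=o$ gives $y_0=0$, and the lemma follows.
\end{proof}

\subsection*{The space of symmetric unitary matrices.}
Let $d=2n+1$ with $n=2l\ge2$, and let $B$ be a triangulation of the closed simply connected manifold $SU(n+1)/SO(n+1)$. Consider the projection $\pi\colon SU(n+1)\to B$ and the Cartan embedding
$$
\kappa\colon B\longrightarrow SU(n+1),\qquad\kappa(\pi(U))=UU^t .
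$$
Let $x_3,x_5,\dots,x_d$ be the generators of $H^*(SU(n+1);\Z)$ described in (A5).

\begin{lemma}\label{lem-cartan}
Suppose that $y\in H^d(B;\Z)$ agrees on $\pi_d(B)$ with $\lambda\kappa^*x_d$, where $\lambda\in\Q$. Then $\lambda\in\Z$.
\end{lemma}

\begin{proof}
1. Conjugation multiplies $x_{2j+1}$ by $(-1)^{j+1}$, and inversion multiplies it by $-1$. So transposition fixes $x_{4j+1}$. Since this class is primitive,
\begin{equation}\label{eq-two}
\pi^*\kappa^*x_{4j+1}=2x_{4j+1}.
\end{equation}
Put $X'=x_5x_9\cdots x_{4l+1}$ and $X''=x_3x_7\cdots x_{4l-1}$. Their degrees are the dimensions of $B$ and $SO(n+1)$. Integration over the fibres of $\pi$ gives
$$
\pm2^l=\langle\pi^*\kappa^*X'\cdot X'',[SU(n+1)]\rangle=\pm\langle\kappa^*X',[B]\rangle\,\langle X'',[SO(n+1)]\rangle .
$$
By Lemma~\ref{lem-even}, each of the $l$ factors of $X''$ restricts to an even class on $SO(n+1)$. Hence the last number is divisible by $2^l$, and so
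\begin{equation}\label{eq-unit}
\langle\kappa^*X',[B]\rangle=\pm1 .
\end{equation}

2. By~\eqref{eq-unit} and (A5), $H^*(B;\Q)$ is the exterior algebra on $\kappa^*x_5,\kappa^*x_9,\dots,\kappa^*x_d$. Write $y=\lambda'\kappa^*x_d+y'$, where $y'$ is a combination of products of the lower generators. Multiply by $\kappa^*(x_5x_9\cdots x_{d-4})$ and evaluate on $[B]$. The term $y'$ drops out, and~\eqref{eq-unit} shows that $\lambda'\in\Z$.

The class $y'$ vanishes on spheres. The class $\kappa^*x_d$ does not, by~\eqref{eq-two} and (A5). Therefore $\lambda=\lambda'$.
\end{proof}

\begin{prop}\label{prop-texture}
Let $d\equiv1\pmod8$ and $d\ge9$. There are a strictly ergodic system $(X,\mu)$ and a class $\gamma\in KO_0(A_\R(X))$ such that $i\tau(\gamma)\in F(X)$ only if $n!$ divides $i$.
\end{prop}

\begin{proof}
The matrices $\kappa(b)$, $b\in B$, are symmetric. By (A5), $\kappa$ defines a class $\xi\in KO^1(B)=KO^d(B)$ with
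$$
\ch_d(c\xi)=\pm\kappa^*x_d/n! .
$$
Let $\eta$ be a cocycle representing this class. It is integral on spheres by (A4). The associated function $h$ satisfies Condition~\ref{cond1}. By Lemmas~\ref{lem-texture} and~\ref{lem-cartan}, it satisfies Condition~\ref{cond2} with $k=n!$.

Let $X$ be given by Proposition~\ref{prop-cut}. The map $X\to W$ and the first component of~\eqref{eq-Phi} yield a map $Y\to B$, under which $\eta$ pulls back to $[h]$. Let $\gamma$ correspond to the pullback of $\xi$ under the isomorphism (A3). Then $\tau(\gamma)=\pm\mu(h)$ by (A2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-main}, part 2)]
There is nothing to prove for $d\le5$. Let $d\ge6$, and let $m$ be as in the statement. By Proposition~\ref{prop-pot} and~\eqref{eq-ind}, we have $m\tau(p)\in F(X)$ for every real projection over every strictly ergodic system. Hence
\begin{equation}\label{eq-all}
m\,\tau(KO_0(A_\R(X)))\subset F(X)
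\end{equation}
for all such systems. Proposition~\ref{prop-gauge} shows that $n!/2$ divides $m$. This settles the cases $d\equiv0,4,5,6,7\pmod8$. For $d\equiv1\pmod8$ we apply Proposition~\ref{prop-texture}.

Finally, let $d=d'+j$, where $d'\equiv1\pmod8$ and $j\in\{1,2\}$. Then $n$ is odd and $d'=2(n-1)+1\ge9$. Take the system $X'$ and the class $\gamma$ of Proposition~\ref{prop-texture} in dimension $d'$. Let $X$ be the product of $X'$ and the $3$-adic odometer of $\Z^j$, with the product action of $\Z^{d'}\times\Z^j$. This system is strictly ergodic, and $F(X)=\bigcup_r3^{-r}F(X')$. The inclusion $A_\R(X')\subset A_\R(X)$ preserves the trace. So~\eqref{eq-all} implies that $(n-1)!$ divides $3^rm$ for some $r$. Since $n$ is odd, the highest power of $2$ dividing $n!$ divides $m$. As $n!/2$ also divides $m$, so does $n!$.
\end{proof}

\section{Appendix. Some Facts from $K$-theory and Topology}

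Let $\Z^d$ act on a compact, metrizable, totally disconnected space $X$. Its \emph{suspension} is $Y=(X\times\R^d)/\!\sim$, where $(\omega,t+x)\sim(T_x\omega,t)$. We use \v Cech cohomology, and $\ch_j$ denotes the component of the Chern character in $H^j(\,\cdot\,;\Q)$. In (A2) and (A3), $(X,\mu)$ is a system.

\begin{itemize}
\item[(A1)] \cite[Section 4]{ADRS}: There is a natural isomorphism $H^j(Y;\Z)\simeq H^j(\Z^d;C(X,\Z))$. In particular, $H^d(Y;\Z)=C(X,\Z)_{\Z^d}$. The class $[f]$ is given by the cochain with value $f(T_x\omega)$ on the cube $x+[0,1]^d$ in the leaf through $\omega$. An invariant measure defines the Ruelle--Sullivan map $\rho\colon H^d(Y;\Q)\to\R$, with $\rho[f]=\mu(f)$.

\item[(A2)] \cite{Con}, \cite[Section 2]{KP}, \cite[Section 9]{ADRS}: The Connes--Thom isomorphism and Morita equivalence give $K^d(Y)\simeq K_0(A(X))$. The trace of the element corresponding to $\xi$ is $\pm\rho(\ch_d\xi)$, with a sign depending only on conventions. This part of~\cite{KP} involves no integrality assumption.

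\item[(A3)] \cite{Kas,Schr}, see also~\cite{Schi}: The same Dirac class defines an isomorphism $KO^d(Y)\simeq KO_0(A_\R(X))$. Complexification intertwines it with the isomorphism in (A2).

\item[(A4)] \cite{Hus}: For a complex bundle, $j!\ch_{2j}$ is the $j$th Newton polynomial in the Chern classes. It equals $(-1)^{j-1}jc_j$ plus products of lower classes. On a sphere the Chern character is integral. Complexification takes the real Bott element of degree $8$ to the fourth power of the complex Bott element, up to sign.

\item[(A5)] \cite{MT}: $H^*(SU(n+1);\Z)$ is an exterior algebra on primitive classes $x_3,x_5,\dots,x_{2n+1}$. Here $x_{2j+1}$ is the desuspension of $c_{j+1}$ of the bundle over $\Sigma SU(n+1)$ defined by the identity clutching function. The class $x_{2n+1}$ is nonzero on $\pi_{2n+1}(SU(n+1))$. The rational cohomology of $SU(2l+1)/SO(2l+1)$ is an exterior algebra on generators of degrees $5,9,\dots,4l+1$.

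\cite{BL}: A continuous map from a compact space to symmetric unitary matrices defines a class in $KO^1$. Its complexification is the class of the same map in $K^1$.

\item[(A6)] \cite{Rie}: Let $0<\vartheta<1/2$. The universal $C^*$-algebra generated by unitaries with $UU'=e^{2\pi\sqrt{-1}\vartheta}U'U$ contains a projection of canonical trace $\vartheta$. Rieffel's construction does not use the irrationality of $\vartheta$.
\end{itemize}

\end{document}
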